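\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\cC{{\mathcal C}}
\def\cK{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\bG{{\overline\Gamma}}
\def\Re{{\mathrm{Re}\,}}

\begin{document}
\title{A Chebotarev Theorem for Transient Potentials on Hyperbolic Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study extensions of shifts of finite type by non-elementary hyperbolic groups at the Gurevich pressure, where the potential is transient. We find the asymptotic behaviour of the Ruelle operator and of the periodic orbits, and express it through Martin kernels. This solves the Chebotarev problem for a closed negatively curved manifold and any proper non-elementary hyperbolic quotient of its fundamental group. The number of closed geodesics of length at most $t$ in a prescribed conjugacy class grows like $e^{\delta t}t^{-5/2}$ if the class is finite, and like $e^{\delta t}t^{-3/2}$ if it is infinite. The formula is uniform, with a Gaussian correction, over all classes of length $O(\sqrt t)$.
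\end{abstract}

\section{Introduction}
Counting periodic orbits of a hyperbolic system usually comes down to understanding the iterates of a Ruelle operator
$$(L_\phi f)(z)=\sum_{Ty=z}e^{\phi(y)}f(y).$$
On a shift of finite type they are described by the Ruelle--Perron--Frobenius theorem \cite{Bow75}. Sarig \cite{Sar99,Sar01} extended this theorem to recurrent potentials on countable Markov shifts. For transient potentials, Cyr \cite{Cyr} constructed eigenmeasures, and Shwartz \cite{Sh19} represented the eigenmeasures and eigenfunctions by means of a Martin boundary. This theory does not tell how fast $L_\phi^n$ decays, which of the many eigenvectors govern the decay, or how many periodic orbits there are.

These questions have a classical geometric form. Let $M$ be a closed negatively curved manifold and let $p:\pi_1(M)\to\Gamma$ be a surjection with kernel $N$. An oriented closed geodesic determines a conjugacy class in $\Gamma$, its \emph{Frobenius class}. The Chebotarev problem asks for the growth of
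$$\pi(t,\cK)=\#\{\text{prime closed geodesics of length}\le t\text{ with Frobenius class }\cK\}.$$
For finite $\Gamma$ it was solved by Sunada \cite{Sun} and by Parry and Pollicott \cite{PP}. For abelian $\Gamma$ see \cite{PS,KS,Lal89a,Pol}. Katsuda \cite{Kat} states the problem for general $\Gamma$ and treats central classes of nilpotent groups. When $\Gamma$ is non-amenable the relevant potential is transient \cite{Jae}, and the critical exponent $\delta$ of $N$ is smaller than the topological entropy \cite{Sta,DS}. For hyperbolic $\Gamma$ the Martin boundary was identified by Shwartz \cite{Sh21} above the critical exponent, and by Bispo and Stadlbauer \cite{BS} at the critical exponent. We know of no asymptotic formula for $\pi(t,\cK)$ in the literature on these covers.

Our aim is to provide one for every class. Write $\|\cK\|$ for the least word length of an element of $\cK$.

\begin{thm}\label{thm:main}
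Let $M$ be a closed Riemannian manifold of negative curvature. Let $p:\pi_1(M)\to\Gamma$ be a surjection onto a non-elementary hyperbolic group, with kernel $N\neq1$, and let $\delta$ be the critical exponent of $N$.
\begin{enumerate}[label={(\arabic*)}]
\item There is $C_*>0$ such that for every finite conjugacy class $\cK$,
$$\pi(t,\cK)\sim C_*\,\#\cK\;\frac{e^{\delta t}}{t^{5/2}}.$$
\item To every infinite conjugacy class $\cK$ one can attach $C_\cK>0$ and $\rho_\cK\ge0$, with $1+\rho_\cK$ comparable to $1+\|\cK\|$, such that
$$\pi(t,\cK)\sim C_\cK\,\frac{e^{\delta t}}{t^{3/2}}\;e^{-\rho_\cK^2/t}.$$
For every $\lambda>0$ this holds uniformly over the infinite classes with $\|\cK\|\le\lambda\sqrt t$.
\item In both cases the counted geodesics equidistribute in $T^1M$ towards a flow-invariant probability measure which does not depend on $\cK$.
\end{enumerate}
\end{thm}

For example, let $M$ be a Heegaard surface of a closed hyperbolic $3$-manifold. Then every non-trivial free homotopy class of the $3$-manifold contains more geodesics of $M$ than the trivial class does, by a factor of order $t$.

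The theorem is deduced from results on Markov shifts. Under the assumptions of Section \ref{sec:assumptions} we show the following.
\begin{enumerate}
\item \underline{A transient Ruelle--Perron--Frobenius theorem:} If $P_G(\phi)=0$ and the shift is mixing, then
$$n^{3/2}(L_\phi^nf)(z)\longrightarrow c_*\int_{\partial\Gamma}\mu_\xi(f)h_\xi(z)\,d\nu(\xi).$$
Here $\mu_\xi$ and $h_\xi$ are the Martin eigenmeasure and eigenfunction at $\xi$, and $\nu$ is a canonical probability measure. The same holds in continuous time (Theorem \ref{thm:rpf}).
\item \underline{Sums over conjugacy classes:} Summing over an infinite class replaces the exponent $3/2$ by $1/2$ and produces a Gaussian factor. The constant is an explicit integral of Martin kernels (Theorem \ref{thm:class}).
\item \underline{Periodic orbits:} The periodic points in each class obey the corresponding law, and their limit distribution is the same for all classes (Corollary \ref{cor:periodic}).
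\item \underline{Non-reversible flows:} If $\Gamma$ is virtually free then no symmetry is needed, and Theorem \ref{thm:main} extends to Anosov flows (Theorem \ref{thm:anosov}).
\end{enumerate}
We do not obtain error terms, and for general $\Gamma$ we do not treat non-reversible potentials.

Our model is the $n^{-3/2}$ local limit theorem for random walks, due to Lalley \cite{Lal93}, Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Gou}, and its version for Brownian motion by Ledrappier and Lim \cite{LL}. From \cite{GL,Gou} we take the induction that gives Ancona's inequality, and the idea of a differential equation for the Green's function. For constant roof functions, the Ancona inequality and the convergence of the Martin eigenmeasures are in \cite{BS}. We need them for a family of potentials, so we give proofs. The final step of \cite{GL,Gou,LL} uses self-adjointness, which the Ruelle operator lacks. We replace it by a decay estimate for complex parameters (Section \ref{sec:complex}).

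\subsection{Group extensions and the Green's function}
Let $(\Sigma,\sigma)$ be a one-sided shift of finite type, with the metric $d_\Sigma(x,x')=2^{-\inf\{i:x_i\ne x'_i\}}$. Let $\psi:\Sigma\to\Gamma$ depend only on $x_0$, and put $\psi_n=\psi\cdot\psi\circ\sigma\cdots\psi\circ\sigma^{n-1}$. The \emph{extension}
$$X^+=\Sigma\times\Gamma,\qquad T(x,g)=(\sigma x,g\psi(x))$$
is a locally compact Markov shift whose \emph{states} are the sets $[i]\times\{g\}$. The group acts on the left and commutes with $T$, and we write $gf=f\circ g^{-1}$. Let $X_g=\Sigma\times\{g\}$. The indicators of $X_g$ and of $\Sigma\times B$ are denoted $1_g$ and $1_B$. Fix $z_e\in X_e$ and put $z_g=gz_e$.

We use a word metric $d$ on $\Gamma$ for which $|\psi|\le1$. Geodesics are denoted $[a,b]$, Gromov products at $e$ are denoted $(a|b)$, and $\bG=\Gamma\cup\partial\Gamma$. For hyperbolic geometry see \cite{CDP}.

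Let $\phi$ and $r>0$ be $\alpha$-H\"older functions on $\Sigma$, lifted to $X^+$, with Birkhoff sums $\phi_n$ and $r_n$. Put $L_s=L_{\phi-sr}$ and $G_s=\sum_{n\ge0}L_s^n$. The \emph{Green's function} and the \emph{Martin kernel} are
$$G_s(f,z)=(G_sf)(z),\qquad K_s(f,z)=\frac{G_s(f,z)}{G_s(1_e,z)}.$$
We also write
$$G_s(a,b)=G_s(1_a,z_b),\qquad H_s(g)=G_s(e,g)G_s(g,e),\qquad \eta(s)=\sum_{g\in\Gamma}H_s(g).$$
Note that $H_s(g^{-1})=H_s(g)$.

The Green's function is a sum over \emph{paths} $y,Ty,\dots,T^ny=z$. For $B\subset\Gamma$, let $G_s^B$ be the sum over the paths that do not visit $\Sigma\times B$. The first entrance, last exit and first return operators are
$$F_s^B=1_B\sum_{n\ge0}(L_s1_{B^c})^n,\qquad E_s^B=\sum_{n\ge0}(1_{B^c}L_s)^n1_B,\qquad Q_s^B=F_s^BL_s1_B .$$
Cutting paths at their visits to $B$ gives
\begin{equation}\label{eq:cut}
G_s=G_s^B+G_sF_s^B=G_s^B+E_s^BG_s,\qquad F_s^B=(1-Q_s^B)1_BG_s .
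\end{equation}

Let $\cC$ be the cone of functions $f\ge0$ with $f(y)\le e^{C_0d_\Sigma(y,y')^\alpha}f(y')$ whenever $y,y'$ lie in the same state. For $C_0$ large, $\cC$ is preserved by $1_B$ and by $L_s$, $|s|\le 1$. Let $\cC_a$ be the set of non-zero elements of $\cC$ supported in $X_a$. Every H\"older function on $X_a$ of norm one is a combination, with bounded coefficients, of at most four elements of $\cC_a$ of bounded supremum.

\subsection{Standing assumptions}\label{sec:assumptions}
\begin{enumerate}[label={(A\arabic*)}]
\item $\Gamma$ is non-elementary hyperbolic and $(X^+,T)$ is topologically transitive.
\item The Gurevich pressure $P_G(\phi)=\limsup\frac1n\log L_0^n1_e(z_e)$ is zero.
\item Either $\Gamma$ is virtually free, or $\phi$ is \emph{reversible}: $G_0(a,b)\asymp G_0(b,a)$.
\item Either the periods $\{r_n(z):T^nz=z\}$ generate a dense subgroup of $\mathbb R$, or $r\equiv1$ and $T$ is topologically mixing (the \emph{lattice case}).
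\end{enumerate}
An extension by a non-amenable group is not recurrent \cite{Jae}, so $G_0(a,b)<\infty$. The constants $C,c>0$, and those implied by $\asymp$ and $O(\cdot)$, depend only on these data unless we say otherwise. The following estimates are proved in the appendix.

\begin{lem}\label{lem:basic}
Let $0\le s\le1$.
\begin{enumerate}[label={(\arabic*)}]
\item (Harnack inequality) If $f\in\cC_a$ and $z\in X_b$ then $G_s(f,z)\asymp\|f\|_\infty G_s(a,b)$. Also $G_s(a,a)\asymp1$, and moving $a$ or $b$ by one step changes $G_s(a,b)$ by a bounded factor. The values of an eigenfunction $h=L_0h\in\cC$ in neighbouring fibres are comparable, and so are the masses of states in neighbouring fibres under an eigenmeasure $\mu=L_0^*\mu\geq 0$.
\item $G_s(a,m)G_s(m,b)\le CG_s(a,b)$ for all $a,m,b$.
\item $\eta(s)<\infty$ for $s>0$, and $\sum_{|g|=n}H_s(g)\le C$ for all $n$.
\end{enumerate}
\end{lem}

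We also fix some geometric data. Choose open sets $V_1,V_2,V_3\subset\bG$ with disjoint closures, each meeting $\partial\Gamma$, and a large constant $D$. Then
\begin{equation}\label{eq:three}
\text{for all }a,b\in\bG\text{ there is }i\text{ with }(a|\cdot)\le D\text{ and }(b|\cdot)\le D\text{ on }V_i .
\end{equation}
Choose a continuous function $\chi:\bG^2\to[0,1]$ which equals $1$ where $(a|b)\le2D$ and vanishes where $(a|b)$ is large enough.

\section{Ancona inequalities at the critical pressure}
In this section we show that paths pass close to every point of the geodesic joining their ends.

\begin{thm}\label{thm:ancona}
There is a function $\epsilon(R)$, defined for large $R$ and decaying faster than any exponential, with the following property. For $0\le s\le1$, $m\in[a,b]$, $f\in\cC_a$ and $z\in X_b$,
\begin{equation}\label{eq:avoid}
G_s^{B(m,R)}(f,z)\le\epsilon(R)\,G_s(f,z_m)\,G_s(1_m,z).
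\end{equation}
Moreover $G_s(a,b)\asymp G_s(a,m)G_s(m,b)$.
\end{thm}

The next lemma is the only place where (A3) is used. It replaces the random barriers of \cite{Gou,BS} by Haagerup's inequality for hyperbolic groups \cite{dlH}: if $\varphi$ is supported in the ball of radius $n\geq 1$, then convolution by $\varphi$ has norm at most $Cn^C\|\varphi\|_2$ on $\ell^2(\Gamma)$.

\begin{lem}\label{lem:pre}
Let $\lambda\geq1$ and let $R$ be large in terms of $\lambda$. If $m\in[a,b]$ and $d(a,b)\le\lambda R$, then $G_0^{B(m,R)}(1_a,z)\le e^{-\lambda R}$ for all $z\in X_b$.
\end{lem}
\begin{proof}
If $\Gamma$ is virtually free then every path from $a$ to $b$ comes within a bounded distance of $m$, and there is nothing to prove. So let $\phi$ be reversible, and take $m=e$.

For a small $\theta>0$, every chain $a=g_0,\dots,g_j=b$ satisfies $e^{-\theta(a|b)}\le C\sum_i e^{-\theta(g_i|g_{i+1})}$. Since $(a|b)=0$, every path has $\sum_i e^{-\theta|g_i|}\ge c$. Hence a path avoiding $B(e,R)$ visits some sphere of radius $n>R$ at least $e^{\theta n/2}$ times. Let $W_n$ be the weight of the paths that do so for a given $n$. Put $B=B(e,\lambda n)$, which contains $a$ and $b$. Marking $n$ of the visits and using Lemma \ref{lem:basic}(1),
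$$\Big(\frac{e^{\theta n/2}}n\Big)^nW_n\le\big((G_01_B)^nG_01_a\big)(z)\le C^{n+1}\!\!\sum_{w_1,\dots,w_n\in B}\!\!G_0(a,w_1)\cdots G_0(w_n,b).$$
By reversibility and Lemma \ref{lem:basic}(3), $\sum_{|g|\le2\lambda n}G_0(e,g)^2\le C\lambda n$. So the matrix $(G_0(w,w'))_{w,w'\in B}$ has norm at most $C(\lambda n)^C$. It follows that $W_n\le e^{-\theta n^2/4}$ for large $n$. Now sum over $n>R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ancona}]
Parametrize $[a,b]$ by $\gamma$ with $\gamma(0)=m$, and let $U^\pm=\bigcup_{j\ge0}B(\gamma(\pm j),j/10)$. Let $\kappa_n$ be the least constant for which (\ref{eq:avoid}) holds for all $f\in\cC_{a'}$ and $z\in X_{b'}$, where $a'\in U^-$ and $b'\in U^+$ are within distance $n$ of $m$. Clearly $\kappa_n=0$ for $n\le R$.

Let $n>R$ and suppose that $0.6n<d(a',m)\le n$. Put $m'=\gamma(-\lfloor n/3\rfloor)$ and $B'=B(m',n/40)$. Then $B'\subset U^-\cap B(m,0.6n)$, and by thinness of quadrilaterals $[a',b']$ passes within a bounded distance of $m'$. The Harnack inequality gives $G_s(f,z_m)G_s(1_m,z)\ge C^{-n}\|f\|_\infty$. So Lemma \ref{lem:pre} gives $G_s^{B'}(f,z)\le\epsilon_nG_s(f,z_m)G_s(1_m,z)$, where $\epsilon_n$ decays faster than any exponential. Cutting the other paths at their first visit to $B'$,
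$$G_s^{B(m,R)}(f,z)\le\epsilon_nG_s(f,z_m)G_s(1_m,z)+\sum_{w\in B'}G_s^{B(m,R)}(1_wF_s^{B'}f,z).$$
Here $1_wF_s^{B'}f\in\cC$ and $\sum_wG_s(1_wF_s^{B'}f,z_m)\le G_s(f,z_m)$. So at the cost $\epsilon_n$ we may replace $a'$ by points of $U^-\cap B(m,0.6n)$. Cutting at a last visit does the same for $b'$. Thus $\kappa_n\le\kappa_{\lfloor0.6n\rfloor}+2\epsilon_n$, and (\ref{eq:avoid}) holds with $\epsilon(R)=2\sum_{n>R}\epsilon_n$.

For a fixed $R$, the paths that visit $B(m,R)$ have weight at most $CG_s(a,m)G_s(m,b)$. Together with Lemma \ref{lem:basic}(2), this proves the last assertion.
\end{proof}

By the Harnack inequality the theorem persists when $m$ is only within a bounded distance of $[a,b]$. In particular, if $m$ is within a bounded distance of all sides of the triangle $a,b,w$ (we call $m$ a \emph{centre}), then
\begin{equation}\label{eq:tripod}
G_s(a,w)G_s(w,b)\asymp G_s(a,b)H_s(m^{-1}w).
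\end{equation}

\begin{cor}\label{cor:diverge}
$\eta(s)\to\infty$ as $s\downarrow0$.
\end{cor}
\begin{proof}
Otherwise $S_n=\sum_{|g|=n}H_0(g)$ is summable. Theorem \ref{thm:ancona} gives $S_{n+n'}\le CS_nS_{n'}$, so $\sum_gH_0(g)e^{\theta|g|}<\infty$ for some $\theta>0$. Put $\widetilde G(a,b)=G_0(a,b)e^{\theta d(a,b)}$. Grouping $w$ by its centre and using (\ref{eq:tripod}),
$$\sum_wG_0(a,w)\widetilde G(w,b)\le CG_0(a,b)\sum_{m\in[a,b]}e^{\theta d(m,b)}\le C\widetilde G(a,b).$$
By induction $\sum_n\binom{n+j}{j}L_0^n1_e(z_e)=G_0^{j+1}1_e(z_e)\le C^{j+1}$ for all $j$. Multiply by $\varepsilon^j$, with $\varepsilon<1/C$, and sum over $j$. We get $\sum_n(1-\varepsilon)^{-n}L_0^n1_e(z_e)<\infty$, which contradicts (A2).
\end{proof}

\section{Martin kernels and a measure on the boundary}

\begin{thm}\label{thm:martin}
Let $a\to\xi\in\partial\Gamma$, $b\to\xi'\in\partial\Gamma$ and $s\to0$ with $s\ge0$. Let $f\in\cC_a$ and $z\in X_b$ vary arbitrarily. Then
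\begin{enumerate}[label={(\arabic*)}]
\item $G_sf/G_s(f,z_e)$ converges locally uniformly to an eigenfunction $h_\xi\in\cC$;
\item $K_s(\cdot,z)$ converges weak$^*$ to an eigenmeasure $\mu_{\xi'}$;
\item if $\xi\ne\xi'$, then $G_s(f,z)/\big(G_s(f,z_e)G_s(1_e,z)\big)$ converges to a number $\Theta(\xi,\xi')\ge c$.
\end{enumerate}
The limits depend only on $\xi$ and $\xi'$, and hence depend on them continuously.
\end{thm}
\begin{proof}
(1) We use Ancona's argument \cite{Anc}. By the Harnack inequality the functions form a precompact family, and every limit $h$ lies in $\cC$ and satisfies $L_0h=h$. Let $(m_n)$ be a geodesic ray from $e$ to $\xi$. Theorem \ref{thm:ancona} gives
\begin{equation}\label{eq:ray}
h(y)\asymp h(z_{m_n})G_0(m_n,w)\qquad\text{for }y\in X_w\text{ and all large }n .
\end{equation}
As $h(z_e)=1$, any two limits $h,\tilde h$ are comparable. Let $t_-$ and $t_+$ be the infimum and supremum of $\tilde h/h$. Let $h'$ be either $\tilde h-t_-h$ or $t_+h-\tilde h$.

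The function $h'$ is a non-negative eigenfunction with $|h'(y)-h'(y')|\le Cd_\Sigma(y,y')^\alpha h(y')$ inside each state. Applying $L_0^n$ gives
$$h'(y)\le e^{C_0d_\Sigma(y,y')^\alpha}\big(h'(y')+C2^{-\alpha n}h(y')\big),$$
so $h'\in\cC$. For any $m$ we have $h'\ge E_0^{\{m\}}h'$ and $G_01_m=E_0^{\{m\}}G_01_m$. Hence $h'\ge c\,h'(z_m)G_01_m$, and by (\ref{eq:ray})
$$h'\ge c\,\limsup_n\frac{h'(z_{m_n})}{h(z_{m_n})}\;h .$$
Since $\inf h'/h=0$, the $\limsup$ vanishes for both choices of $h'$. Adding them gives $t_+=t_-$, so $h=\tilde h$.

(2) An eigenmeasure gives a cylinder $Z$ of length $n$ the mass $\mu(L_0^n1_Z)$, and $L_0^n1_Z$ lies in some $\cC_w$. So an inequality between two eigenmeasures on all fibres extends, up to a constant, to all sets. Now repeat the proof of (1) along a ray to $\xi'$. Every limit satisfies $\mu(X_w)\asymp G_0(w,m_n)\mu(X_{m_n})$. Every eigenmeasure $\mu'\geq0$ satisfies $\mu'(X_w)\ge\mu'(F_0^{\{m\}}1_w)\ge cG_0(w,m)\mu'(X_m)$.

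(3) The geodesics $[a,b]$ stay within a fixed distance of $e$. Let $B=B(e,R)$. By (\ref{eq:cut}) and (\ref{eq:avoid}), the ratio equals
$$K_s\Big((1-Q_s^B)1_B\frac{G_sf}{G_s(f,z_e)},\,z\Big)$$
up to an error which tends to zero uniformly as $R\to\infty$. For fixed $R$, Dini's theorem shows that $Q_s^B\to Q_0^B$ in the supremum operator norm. So this expression converges to $\mu_{\xi'}((1-Q_0^B)1_Bh_\xi)$. Hence the ratio converges. The lower bound is Lemma \ref{lem:basic}(2).
\end{proof}

For $a\in\Gamma$ we put $\Theta(a,\xi)=\mu_\xi(1_a)/G_0(a,e)\ge c$. Then (3) remains true for fixed $a$ and $f=1_a$.

\begin{prop}\label{prop:nu}
There is a probability measure $\nu$ of full support on $\partial\Gamma$ such that, as $s\downarrow0$,
$$\frac1{\eta(s)}\sum_gH_s(g)\,\delta_g\otimes\delta_{g^{-1}}\longrightarrow\nu\otimes\nu\qquad\text{on }\bG^2 .$$
\end{prop}
\begin{proof}
Let $\varphi\ge0$ be continuous on $\bG$. Let $\nu'$ be a limit of $\eta(s)^{-1}\sum H_s(g)\varphi(g^{-1})\delta_g$. By Corollary \ref{cor:diverge} it is carried by $\partial\Gamma$. Fix $k\in\Gamma$. As $g\to\xi$ and $s\to0$, we have $\varphi(g^{-1}k)-\varphi(g^{-1})\to0$ and
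$$\frac{H_s(k^{-1}g)}{H_s(g)}\longrightarrow J_k(\xi):=\mu_\xi(1_k)h_\xi(z_k).$$
Therefore
\begin{equation}\label{eq:conf}
k_*\nu'=J_k\,\nu'\qquad\text{for all }k\in\Gamma .
\end{equation}

We claim that (\ref{eq:conf}) has only one positive solution up to scaling. A non-zero solution has full support, since $\Gamma$ acts minimally on $\partial\Gamma$. On the shadow $O_k=k\{\xi:(k^{-1}|\xi)\le D\}$, Theorem \ref{thm:ancona} gives $J_k\asymp1/H_0(k)$. By (\ref{eq:three}), $k^{-1}O_k$ contains some $V_i\cap\partial\Gamma$. So $\nu'(O_k)\asymp H_0(k)$, with constants depending on $\nu'$. The shadows with $|k|=n$ cover $\partial\Gamma$ with bounded multiplicity, and their diameters tend to zero. Hence any two non-zero solutions $\nu',\nu''$ are comparable. If $t$ is maximal with $\nu'-t\nu''\ge0$, then $\nu'-t\nu''$ is a solution which is not comparable to $\nu''$, so it vanishes. This proves the claim.

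Let $\nu$ be the probability solution. Taking $\varphi=1$ shows that both marginals converge to $\nu$, because $H_s(g^{-1})=H_s(g)$. For general $\varphi$ the limit $\nu'$ has mass $\nu(\varphi)$, so $\nu'=\nu(\varphi)\nu$.
\end{proof}

We shall use the proposition as follows. Suppose that a bounded quantity, depending on $g$ and $s$, converges to a continuous function of $(\omega,\zeta)$ whenever $g\to\omega$, $g^{-1}\to\zeta$ and $s\to0$. Then its average with weights $H_s(g)/\eta(s)$ converges to the integral of that function against $\nu\otimes\nu$. Put
$$\Pi(f,z)=\int\mu_\xi(f)h_\xi(z)\,d\nu(\xi),\qquad\kappa(\xi)=\mu_\xi(1_e\,r\,h_\xi).$$

\section{The singularity of the Green's function}

\begin{thm}\label{thm:sing}
There are $c_0>0$ and a left-invariant function $A\ge0$ on $\Gamma^2$, with $1+A\asymp1+d$, such that the following hold.
\begin{enumerate}[label={(\arabic*)}]
\item $\eta(s)\sim c_0s^{-1/2}$ as $s\downarrow0$.
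\item For fixed $f\in\cC_a$ and $z\in X^+$, we have $-\partial_sG_s(f,z)\sim\nu(\kappa)\Pi(f,z)\,\eta(s)$.
\item For every $\varepsilon>0$ there is $C_\varepsilon$ such that for all small $s$, all $f\in\cC_a$ and all $z\in X_b$,
$$\Big|\log\frac{G_s(f,z)}{G_0(f,z)}+2c_0A(a,b)\sqrt s\,\Big|\le\big(\varepsilon\,d(a,b)+C_\varepsilon\big)\sqrt s .$$
\end{enumerate}
\end{thm}
\begin{proof}
\underline{One marked point.} For $\Re s>0$,
\begin{equation}\label{eq:deriv}
-\partial_sG_s=G_s\,r\,G_s-rG_s .
\end{equation}
Let $f\in\cC_a$ and $z\in X_b$. Suppose that $s\to0$ and that $w^{-1}a$ and $w^{-1}b$ both tend to $\zeta\in\partial\Gamma$. Translating by $w^{-1}$ and applying Theorem \ref{thm:martin},
\begin{equation}\label{eq:mark}
G_s(1_wrG_sf,z)\sim\kappa(\zeta)\,G_s(f,z_w)\,G_s(1_w,z).
\end{equation}
If $f$ and $z$ are fixed, $w\to\omega$ and $w^{-1}\to\zeta$, then the right-hand side is asymptotic to $\kappa(\zeta)\mu_\omega(f)h_\omega(z)H_s(w)$. Summing over $w$ proves (2).

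\underline{Tripods.} Now let $f$ and $z$ vary, and put $J(w)=G_s(1_wrG_sf,z)/G_s(f,z)$. Then
$$-\partial_s\log G_s(f,z)=\sum_wJ(w)-r(z),$$
and by (\ref{eq:tripod}) we have $J(w)\asymp H_s(m^{-1}w)$ for any centre $m$ of $a,b,w$.

Let $\Xi_0(a,b,w)=\chi(a,b)\chi(b,w)\chi(w,a)$. On its support $e$ is a centre. The set of centres of a triangle is bounded, and at least one of its points $m$ has $\Xi_0(m^{-1}a,m^{-1}b,m^{-1}w)=1$. So we may divide $\Xi_0$ by the maximum of $1$ and a fixed finite sum of its translates. This gives a continuous function $\Xi$ on $\bG^3$ with $\sum_m\Xi(m^{-1}a,m^{-1}b,m^{-1}w)=1$ on $\Gamma^3$. Put
$$J_m=\sum_w\Xi(m^{-1}a,m^{-1}b,m^{-1}w)J(w).$$
Then $J_m\le C\eta(s)$, and $J_m=0$ unless $m$ is within a bounded distance of $[a,b]$.

Let $m=e$, $a\to\xi$, $b\to\xi'$ and $s\to0$. Suppose that $w\to\omega$ and $w^{-1}\to\zeta$ with $\Xi(a,b,w)\ne0$. Then $w^{-1}a$ and $w^{-1}b$ tend to $\zeta$. By (\ref{eq:mark}) and Theorem \ref{thm:martin}(3),
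$$\frac{J(w)}{H_s(w)}\longrightarrow\kappa(\zeta)\,\frac{\Theta(\xi,\omega)\Theta(\omega,\xi')}{\Theta(\xi,\xi')}.$$
By Proposition \ref{prop:nu},
$$\frac{J_e}{\eta(s)}\longrightarrow\Phi(\xi,\xi'):=\nu(\kappa)\int\Xi(\xi,\xi',\omega)\frac{\Theta(\xi,\omega)\Theta(\omega,\xi')}{\Theta(\xi,\xi')}\,d\nu(\omega).$$
The function $\Phi$ is continuous and vanishes near the diagonal. Extend it to a continuous function $\Phi\ge0$ on $\bG^2$ which vanishes where $(a|b)$ is large, and define
\begin{equation}\label{eq:A}
A(a,b)=\sum_m\Phi(m^{-1}a,m^{-1}b).
\end{equation}
By compactness, $J_m/\eta(s)$ is within $\varepsilon$ of $\Phi(m^{-1}a,m^{-1}b)$ once $s$ is small and $m$ is far from both $a$ and $b$. Only $O(1+d(a,b))$ points $m$ contribute. So for every $\varepsilon>0$ and all small $s$,
\begin{equation}\label{eq:logder}
\big|\partial_s\log G_s(f,z)+\eta(s)A(a,b)\big|\le\eta(s)\big(\varepsilon\,d(a,b)+C_\varepsilon\big).
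\end{equation}

Clearly $A\le C(1+d)$. Conversely, by (\ref{eq:three}) each $m\in[a,b]$ is a centre of $a,b,w$ for all $w$ in some $mV_i$. Since $\nu(V_i)>0$, these $w$ contribute at least $c\eta(s)$ to $\sum J(w)$ when $s$ is small. Each $w$ is counted boundedly many times. So (\ref{eq:logder}) gives $A\ge cd-C$. In particular $\Phi$ does not vanish identically on $\partial\Gamma^2$.

\underline{The differential equation.} Substituting $a=m^{-1}$ and $b=m^{-1}g$,
$$\sum_gH_s(g)A(e,g)=\sum_{a,b}H_s(a^{-1}b)\Phi(a,b).$$
On the support of $\Phi$, the ratio $H_s(a^{-1}b)/(H_s(a)H_s(b))$ is bounded and tends to $\Theta(\xi,\xi')\Theta(\xi',\xi)$. So the sum is asymptotic to $c_1\eta(s)^2$, where
$$c_1=\iint\Theta(\xi,\xi')\Theta(\xi',\xi)\Phi(\xi,\xi')\,d\nu(\xi)d\nu(\xi')>0 .$$
It follows that $\sum H_s(g)|g|=O(\eta^2)$. Apply (\ref{eq:logder}) to both factors of $H_s(g)$, and use $A(g,e)=A(e,g^{-1})$. We obtain $-\eta'\sim2c_1\eta^3$, that is, $(\eta^{-2})'\to4c_1$. This proves (1) with $c_0=(4c_1)^{-1/2}$. Integrating (\ref{eq:logder}) proves (3).
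\end{proof}

\section{Complex parameters}\label{sec:complex}
Fix $Y>0$, with $Y=\pi$ in the lattice case, and let
$$\cS=\{s\neq0:0\le\Re s\le1,\ |\mathrm{Im}\,s|\le Y\}.$$
In this section constants may depend on $Y$. Let $\|f\|_a$ be the $\alpha$-H\"older norm on $X_a$. Let $\|\cdot\|_{a,b}$ be the norm of an operator from H\"older functions on $X_a$ to H\"older functions on $X_b$. Put $\Delta_s(n)=(1+n|s|^{1/2})^{-3}$.

\begin{thm}\label{thm:complex}
For $s\in\cS$ and $a,b\in\Gamma$,
$$\|G_s\|_{a,b}\le CG_0(a,b)\,\Delta_s(d(a,b)).$$
If moreover $\Re s>0$, then $\|\partial_sG_s\|_{a,b}\le C|s|^{-1}G_0(a,b)\,\Delta_s(d(a,b))$.
\end{thm}

Let $\widehat L_s$ be the part of $L_s^n$ that corresponds to any given set of words of states. Bounded distortion gives the usual Lasota--Yorke inequality: for $f$ supported in $X_a$,
\begin{equation}\label{eq:LY}
\|\widehat L_sf\|_b\le C\big(\|f\|_\infty+2^{-\alpha n}\|f\|_a\big)\sup_{X_b}\widehat L_01_a .
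\end{equation}
Summing over $n$, the norms of $G_s$, $G_s^B$ and $Q_s^B$ are at most $C$ times the corresponding positive weights at $s=0$. In particular
$$V_s(a,b):=\|G_s\|_{a,b}/G_0(a,b)\le C .$$
Let $m\in[a,b]$ and $B=B(m,R)$. By (\ref{eq:cut}) we have $G_s=G_s^B+G_s(1-Q_s^B)1_BG_s$. Theorem \ref{thm:ancona} and Lemma \ref{lem:basic} then give, for some $C_1\ge2$,
\begin{equation}\label{eq:submult}
V_s(a,b)\le C\epsilon(R)+C_1^R\,\max_{w\in B}V_s(a,w)\,\max_{w\in B}V_s(w,b).
\end{equation}

\begin{lem}\label{lem:small}
Let $s_j\in\cS$ and $d_j=d(a_j,b_j)\to\infty$.
\begin{enumerate}[label={(\arabic*)}]
\item If $d_j|s_j|^{1/2}\to\tau\in(0,\infty)$, then $\limsup V_{s_j}(a_j,b_j)\le Ce^{-c\tau}$.
\item If $s_j\to s_*\ne0$, then $V_{s_j}(a_j,b_j)\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
We first bound $|G_{s_j}(f_j,y_j)|/G_0(f_j,y_j)$ for arbitrary $f_j\in\cC_{a_j}$ and $y_j\in X_{b_j}$.

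(1) Put $A_j=A(a_j,b_j)$. The function $q\mapsto G_{q/A_j^2}(f_j,y_j)/G_0(f_j,y_j)$ is the Laplace transform of a probability measure on $[0,\infty)$. By Theorem \ref{thm:sing}(3) it converges to $e^{-2c_0\sqrt q}$ for real $q\ge0$. So these measures converge weakly, and the convergence is locally uniform on $\Re q\ge0$. Take $q=s_jA_j^2$, whose modulus is comparable to $\tau^2$. Since $\Re\sqrt q\ge\sqrt{|q|/2}$, the ratio has $\limsup$ at most $e^{-c\tau}$.

(2) Translate so that $b_j=e$. Divide $G_{s_j}f_j$ and $G_0f_j$ by $G_0(f_j,z_e)$ and pass to a subsequence. We obtain limits $u$ and $h\in\cC$ with
$$L_{s_*}u=u,\qquad L_0h=h,\qquad|u|\le h,\qquad\|u\|_w\le Ch(z_w)\ \text{ for all }w .$$
We must show that $u=0$. Suppose that $t=\sup|u|/h>0$. The pairs with these properties and $h(z_e)=1$ form a compact set, which is invariant under translation followed by normalization. So we may assume that the supremum is attained at a point $z$. Then equality holds throughout
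$$th(z)=|u(z)|\le\sum_{Ty=z}e^{\phi(y)-\Re s_*r(y)}|u(y)|\le th(z).$$
Hence $\Re s_*=0$. Moreover $v=u/(th)$ satisfies $|v(y)|=1$ and $v(Ty)=e^{-s_*r(y)}v(y)$ for all $y\in T^{-1}z$. By induction this holds on the backward orbit of $z$, which is dense, and so it holds everywhere. Thus $e^{-s_*r_n(y)}=1$ whenever $T^ny=y$. This contradicts (A4).

By linearity we now have the required bounds for the supremum norm of $G_{s_j}f$, uniformly over $\|f\|_{a_j}\le1$. They also hold on the fibres within any fixed distance $n$ of $b_j$. On $X_{b_j}$ we have $G_{s_j}f=L_{s_j}^nG_{s_j}f$. Apply (\ref{eq:LY}), and note that
$$\sum_wG_0(a,w)\sup_{X_b}L_0^n1_w\le CG_0(a,b).$$
This gives the same bounds for the H\"older norm, up to a constant factor and an additive error $C2^{-\alpha n}$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
We claim that for every $\varepsilon>0$ there is $\tau$ such that $V_s(a,b)\le\varepsilon$ whenever $s\in\cS$ and $d(a,b)\ge\tau|s|^{-1/2}$. Choose $R$ with $C\epsilon(R)\le\varepsilon/2$. Apply (\ref{eq:submult}) with $d(a,m)=\lfloor\tau|s|^{-1/2}\rfloor$, and bound the last factor by $C$. For $\tau$ large, Lemma \ref{lem:small}(1) proves the claim for all small $|s|$. For the remaining $s$ use Lemma \ref{lem:small}(2), increasing $\tau$ if necessary.

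Fix a large integer $j_0$. Take $\varepsilon=64^{-j_0}$, with $\tau$ so large that $n_0=\tau|s|^{-1/2}\ge j_0+1$ for all $s\in\cS$. Let $v_j$ be the supremum of $V_s(a,b)$ over $d(a,b)\ge4^jn_0$. We show by induction that $v_j\le64^{-(j+j_0)}$. Apply (\ref{eq:submult}) at the midpoint of $[a,b]$, with $R=\lfloor(j+j_0)/\log_2C_1\rfloor$. Then
$$v_{j+1}\le C\epsilon(R)+2^{j+j_0}v_j^2\le64^{-(j+j_0+1)},$$
because $\epsilon$ decays faster than any exponential and $j_0$ is large. This proves the first bound.

For the second bound use (\ref{eq:deriv}), and let $n=d(a,b)$. Group the points $w$ by the distance $j$ from $a$ to their centre and the distance $i$ from the centre to $w$. By (\ref{eq:tripod}) and Lemma \ref{lem:basic}(3),
$$\sum_w\|G_s\|_{a,w}\|G_s\|_{w,b}\le CG_0(a,b)\sum_{j=0}^n\sum_{i\ge0}\Delta_s(j+i)\Delta_s(n-j+i).$$
One of $j$ and $n-j$ is at least $n/2$. So the double sum is at most $C\Delta_s(n)\sum_{i,j\ge0}\Delta_s(i+j)\le C|s|^{-1}\Delta_s(n)$.
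\end{proof}

\section{Renewal theorems}
For $u\in C_c(\mathbb R)$ put
$$U_t(f,z)=\sum_{n\ge0}\sum_{T^ny=z}e^{\phi_n(y)}f(y)\,u(r_n(y)-t).$$
In the lattice case $t$ is an integer and $\int u$ stands for $\sum_nu(n)$. There $U_t(f,z)=L_\phi^tf(z)$ for a suitable $u$.

\begin{thm}\label{thm:rpf}
Assume (A1)--(A4) and let $c_*=c_0\nu(\kappa)/\sqrt\pi$. For every compactly supported H\"older function $f$ and every $z\in X^+$,
$$t^{3/2}\,U_t(f,z)\longrightarrow c_*\,\Pi(f,z)\int u\qquad(t\to\infty).$$
\end{thm}

We use the following Tauberian lemma, which is proved in the appendix.

\begin{lem}\label{lem:taub}
Let $t_j\to\infty$ and $\rho\ge0$. Let $\mathcal R_j$ be positive measures on $[0,\infty)$, carried by $\mathbb Z$ in the lattice case, with Laplace transforms $\Lambda_j$. Assume that
\begin{enumerate}[label={(\arabic*)}]
\item $t_j^{-1/2}\Lambda_j(q/t_j)\to q^{-1/2}e^{-2\rho\sqrt q}$ for every real $q>0$;
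\item for every admissible $Y$ we have $|\Lambda_j'(s)|\le C_Y|s|^{-3/2}$ on $\cS\cap\{\Re s>0\}$.
\end{enumerate}
Then $t_j^{1/2}\int u(x-t_j)\,d\mathcal R_j(x)\to\pi^{-1/2}e^{-\rho^2}\int u$ for all $u\in C_c(\mathbb R)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:rpf}]
By linearity assume that $f\in\cC_a$. The function $s\mapsto G_s(f,z)$ is the Laplace transform of a positive measure $\mathcal R$, and $U_t(f,z)=\int u(x-t)\,d\mathcal R(x)$. Apply the lemma with $\rho=0$ to $x\,d\mathcal R(x)$ divided by $c_0\nu(\kappa)\Pi(f,z)$. Condition (1) follows from Theorem \ref{thm:sing}(1) and (2). For condition (2), differentiate (\ref{eq:deriv}) and use Theorem \ref{thm:complex}:
$$|\partial_s^2G_s(f,z)|\le C|s|^{-1}\sum_wH_0(w)\Delta_s(|w|)\le C|s|^{-3/2},$$
where $C$ depends on $f$ and $z$.
\end{proof}

We turn to conjugacy classes. Let $\cK^*=\{k\in\cK:|k|\le\|\cK\|+D\}$, and call its elements \emph{short}. The next lemma collects standard facts; see the appendix.

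\begin{lem}\label{lem:conj}
\begin{enumerate}[label={(\arabic*)}]
\item For $g\in\cK$ there is $m\in[e,g]$ such that $k=m^{-1}gm$ is short and $|g|\ge2|m|+|k|-D$.
\item $\|\cK\|$ differs from $\lim|g^n|/n$ by a bounded amount.
\item If $k$ is short and $|k|$ is large, then $e,k,\dots,k^n$ lie, in this order, within a bounded distance of $[e,k^n]$.
\end{enumerate}
\end{lem}

For $v\in\bG$ and $k\in\Gamma$, let $W_0(v,k)=\chi(v,kv)\chi(k^{-1},v)$ if $k$ is short in its class, and $W_0(v,k)=0$ otherwise. For $v\in\Gamma$,
$$2|v|+|k|-d(v,kv)=2(v|kv)+2(k^{-1}|v).$$
Fix $g\in\cK$ and consider the points $m$ with $W_0(m^{-1},m^{-1}gm)\ne0$. They are all within a bounded distance of the point of $[e,g]$ at distance $(|g|-\|\cK\|)/2$ from $e$. By Lemma \ref{lem:conj}(1), $W_0=1$ for at least one of them. Let
$$W(v,k)=W_0(v,k)\Big/\max\Big(1,\sum_{|w|\le C}W_0(w^{-1}v,w^{-1}kw)\Big)$$
with $C$ large. Then $W(\cdot,k)$ is continuous on $\bG$, and $\sum_mW(m^{-1},m^{-1}gm)=1$ for every $g$. Define
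$$I(k)=\int W(\omega,k)\,\Theta(\omega,k\omega)\,\Theta(k^{-1},\omega)\,d\nu(\omega),\qquad\beta_\cK=\sum_{k\in\cK^*}G_0(e,k)I(k).$$
Choose $k_\cK\in\cK^*$, put $\rho_\cK=c_0A(e,k_\cK)$, and set
$$p(t,\cK)=\begin{cases}c_*\,\#\cK\;t^{-3/2}&\cK\text{ finite},\\[2pt]\pi^{-1/2}c_0\,\beta_\cK\;t^{-1/2}e^{-\rho_\cK^2/t}&\cK\text{ infinite}.\end{cases}$$

\begin{thm}\label{thm:class}
Assume (A1)--(A4). For infinite classes $\beta_\cK\asymp\sum_{k\in\cK^*}G_0(e,k)$. If $f$ is H\"older and supported in $X_e$, and $z\in X_e$, then
$$\frac1{p(t,\cK)}\sum_{g\in\cK}U_t(f,gz)\longrightarrow\Pi(f,z)\int u\qquad(t\to\infty).$$
For every $\lambda$ the convergence is uniform over all classes with $\|\cK\|\le\lambda\sqrt t$.
\end{thm}
\begin{proof}
We may assume that $f\in\cC_e$.

\underline{Finite classes.} If the class of $g$ is finite then $g$ has finite order, since an element of infinite order has a virtually cyclic centralizer. So there are only finitely many such classes. Moreover $d(a,g^{-1}a)$ is bounded in $a$, so $h_\xi\circ g$ is a multiple of $h_\xi$ by Theorem \ref{thm:martin}(1). The factor is $1$ because $g$ has finite order. Thus $\Pi(f,gz)=\Pi(f,z)$, and Theorem \ref{thm:rpf} applies.

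From now on $\cK$ is infinite. Put $R_\cK(s)=\sum_{g\in\cK}G_s(f,gz)$. Writing $g=v^{-1}kv$,
\begin{equation}\label{eq:R}
R_\cK(s)=\sum_{k\in\cK^*}\sum_{v\in\Gamma}W(v,k)\,G_s(vf,kvz).
\end{equation}
On the support of $W$, Theorem \ref{thm:ancona} gives $G_s(v,kv)\asymp H_s(v)G_s(e,k)$ for $0\le s\le1$. Also $d(v,kv)\ge|v|-C$ there.

\underline{Size of $\beta_\cK$.} Clearly $I(k)\le C$. Let $k$ be short with $|k|$ large. Choose $V_i$ as in (\ref{eq:three}) for the points $k$ and $k^{-1}$. For $\omega\in V_i$ the product $(k|k\omega)$ is large, so $(\omega|k\omega)\le2D$ and $W(\omega,k)\ge c$. Hence $I(k)\ge c$. This covers all but finitely many classes. For each remaining infinite class, $W_0(v,k)=1$ for infinitely many pairs $(v,k)$ with $k\in\cK^*$. So some $W(\cdot,k)$ is non-zero on $\partial\Gamma$, and $\beta_\cK>0$.

\underline{The inner sum.} We claim that, uniformly over all short $k$,
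\begin{equation}\label{eq:inner}
I_s(k):=\frac{\sum_vW(v,k)G_s(vf,kvz)}{\eta(s)G_s(e,k)}\longrightarrow\Pi(f,z)I(k)\qquad(s\downarrow0).
\end{equation}
Consider a sequence along which $s\to0$ and either $k$ is constant, or $k\to k^+$ and $k^{-1}\to k^-$ in $\partial\Gamma$. In the second case $kv\to k^+$ uniformly on the support of $\chi(k^{-1},v)$. The same applies to the conjugates of $k$ that appear in the denominator of $W$. So, after passing to a subsequence, $W(\cdot,k)$ converges uniformly on $\bG$.

Let $v\to\omega$ and $v^{-1}\to\zeta$ with $W(v,k)\ne0$. Then $(kv)^{-1}\to\zeta$, because $(k^{-1}|v)$ is bounded. Write $\omega'=\lim kv$, and put $k^-=k^{-1}$ if $k$ is constant. Theorem \ref{thm:martin} gives
\begin{align*}
G_s(vf,kvz)&\sim\Theta(\omega,\omega')\,G_s(vf,z_e)\,G_s(1_e,kvz)\\
&\sim\Theta(\omega,\omega')\,\mu_\zeta(f)G_s(v,e)\,h_\zeta(z)G_s(k^{-1},v)\\
&\sim\Theta(\omega,\omega')\Theta(k^-,\omega)\,\mu_\zeta(f)h_\zeta(z)\,H_s(v)\,G_s(e,k).
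\end{align*}
By Proposition \ref{prop:nu}, $I_s(k)$ converges along the subsequence, to a limit that does not depend on how $s$ tends to zero. For constant $k$ the limit is $\Pi(f,z)I(k)$. If the convergence were not uniform, there would be points $k_j$ and two sequences $s_j,s_j'\to0$ with $I_{s_j}(k_j)-I_{s_j'}(k_j)$ bounded away from zero. This is impossible, so (\ref{eq:inner}) holds.

\underline{The function $A$ on short elements.} Let $k$ and $k'=w^{-1}kw$ be short, with $\|\cK\|$ large. The function $\Phi$ in (\ref{eq:A}) is uniformly continuous on $\bG^2$. So by Lemma \ref{lem:conj}(3), for every $\varepsilon>0$,
$$|A(e,k^n)-nA(e,k)|\le n(\varepsilon\|\cK\|+C_\varepsilon),$$
and likewise for $k'$. Uniform continuity also gives $A(e,k'^n)=A(w,k^nw)=A(e,k^n)+o(n)$ as $n\to\infty$. Hence
$$|A(e,k)-A(e,k')|\le2(\varepsilon\|\cK\|+C_\varepsilon).$$
After increasing $C_\varepsilon$ this holds for all classes.

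\underline{Conclusion.} Let $t_j\to\infty$ and $\|\cK_j\|\le\lambda\sqrt{t_j}$. Passing to a subsequence, assume that $\rho_{\cK_j}/\sqrt{t_j}\to\rho$. By the last step and Theorem \ref{thm:sing}(3),
$$G_{q/t_j}(e,k)/G_0(e,k)\to e^{-2\rho\sqrt q}\qquad\text{uniformly over }k\in\cK_j^* .$$
By (\ref{eq:R}), (\ref{eq:inner}) and the size of $\beta_\cK$, the functions $\Lambda_j=R_{\cK_j}/(c_0\beta_{\cK_j}\Pi(f,z))$ satisfy condition (1) of Lemma \ref{lem:taub}. By (\ref{eq:R}) and Theorem \ref{thm:complex},
$$|R'_\cK(s)|\le C|s|^{-1}\sum_{k\in\cK^*}G_0(e,k)\sum_vH_0(v)\Delta_s(|v|)\le C\beta_\cK|s|^{-3/2}.$$
This is condition (2), and the lemma completes the proof.
\end{proof}

Define a finite measure on $\Sigma$ by $\mathsf m(\Psi)=\int\mu_\xi(1_e\Psi h_\xi)\,d\nu(\xi)$.

\begin{cor}\label{cor:periodic}
For $\Psi\in C(\Sigma)$, uniformly over $\|\cK\|\le\lambda\sqrt t$,
$$\frac1{p(t,\cK)}\sum_{n\ge1}\ \sum_{\substack{\sigma^nx=x\\\psi_n(x)\in\cK}}e^{\phi_n(x)}\Psi(x)\,u(r_n(x)-t)\longrightarrow\mathsf m(\Psi)\int u .$$
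\end{cor}
\begin{proof}
We argue as in \cite{Lal89b}, assuming $\Psi,u\ge0$. Partition $\Sigma$ into cylinders $Z$ of length $j$ and choose $x_Z\in Z$. For $n\ge j$, the map $x\mapsto x_0\dots x_{n-1}x_Z$ is a bijection from the points of period $n$ in $Z$ to $Z\cap\sigma^{-n}x_Z$. It preserves $\psi_n$, and it changes $\phi_n$ and $r_n$ by $O(2^{-\alpha j})$. Apply Theorem \ref{thm:class} with $f=1_{Z\times\{e\}}$, $z=(x_Z,e)$, and functions approximating $u$ from above and below. Since the $h_\xi$ are equicontinuous on $X_e$,
$$\sum_Z\Psi(x_Z)\,\Pi\big(1_{Z\times\{e\}},(x_Z,e)\big)\to\mathsf m(\Psi)\qquad(j\to\infty).\qedhere$$
\end{proof}

\section{Applications to closed geodesics}
We prove Theorem \ref{thm:main} together with its version for non-reversible flows.

\begin{thm}\label{thm:anosov}
Consider an Anosov flow on a closed manifold $V$, and a regular cover $\widehat V$ whose deck group $\Gamma$ is virtually free and non-elementary. Assume that the lifted flow is topologically transitive and that its periods generate a dense subgroup of $\mathbb R$. Then the conclusions of Theorem \ref{thm:main} hold for the prime closed orbits, with some $\delta>0$.
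\end{thm}

In Theorem \ref{thm:main}, let $V=T^1M$ and $\widehat V=T^1(\widetilde M/N)$. The limit set of $N$ is the whole sphere at infinity. Hence the lifted flow is transitive \cite{Ebe}, and its periods generate a dense subgroup \cite{Dal}.

\subsection{Coding}
Take a Markov family of small sections \cite{Bow73}. It presents $V$ as a boundedly finite-to-one factor of the suspension of a two-sided shift of finite type under a H\"older roof function. The closed orbits that meet the boundary of a section lie in a closed invariant set $V_0\ne V$. The other prime closed orbits correspond bijectively to the prime symbolic orbits over them. Since $V_0$ is closed and invariant, there is a word $\underline w$ which occurs in no sequence coding an orbit in $V_0$.

The roof function is cohomologous to a one-sided H\"older function $r$ \cite{Bow75}. After averaging along orbits we may take $r>0$. Lifting the sections to $\widehat V$ defines $\psi$, and the Frobenius class of a periodic point $x$ of period $n$ is the class of $\psi_n(x)$; see \cite{DS}. After recoding, $\psi$ depends on one coordinate.

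A residual set of points of $\widehat V$ have a dense forward orbit that misses the boundaries of the sections. This gives (A1). Every closed orbit in $\widehat V$ has a bounded multiple which is a period of $T$. This gives (A4). Let $\delta$ be the number with $P_G(-\delta r)=0$, and put $\phi=-\delta r$. Then (A2) holds, and $\delta>0$ because $X^+$ has positive entropy.

\begin{lem}
For the geodesic flow, $\delta$ is the critical exponent of $N$ and $\phi$ is reversible.
\end{lem}
\begin{proof}
Fix $o\in\widetilde M$. Lifting the sections to $T^1\widetilde M$ assigns to each word of length $n$ an element $\gamma\in\pi_1(M)$ with $p(\gamma)=\psi_n$ and $d(o,\gamma o)=r_n+O(1)$.

This assignment is boundedly many-to-one. Indeed, take two words with the same $\gamma$ and the same first and last symbols, and extend them by a common past and a common future. The resulting sequences code geodesics of $\widetilde M$ with the same endpoints, hence the same geodesic. The coding is boundedly finite-to-one, and $n$ is determined up to $O(1)$ by $\gamma$ and the sequence.

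Conversely, coding the geodesic through $o$ and $\gamma o$ shows that every $\gamma$ is obtained, up to multiplication on both sides by elements of a finite set. The proof of the Harnack inequality applies to $|s|\le1$ with values in $[0,\infty]$. Therefore
$$G_s(e,g)\asymp\sum_{p(\gamma)=g}e^{-(\delta+s)d(o,\gamma o)}\qquad(|s|\le1).$$
Taking $g=e$ identifies $\delta$. The right-hand side is invariant under $g\mapsto g^{-1}$, which gives reversibility.
\end{proof}

So (A1)--(A4) hold in both theorems.

\subsection{Negligible orbits}
\begin{lem}\label{lem:negl}
Let $\|\cK\|\le\lambda\sqrt t$. Among the closed orbits of length at most $t$ and class $\cK$, only $O(e^{(\delta-c)t})$ are shorter than $t/2$, or are not prime, or lie in $V_0$. The implied constant depends on $\lambda$. The same bound holds for symbolic orbits.
\end{lem}
\begin{proof}
Consider a closed orbit of length $\ell\le t$ and class $\cK$. Its lift gives a path in $\Gamma$ of length $O(\ell)$ from some point $a$ to $ga$, where $g\in\cK$. By Lemma \ref{lem:conj}(1), some $m\in[a,ga]$ has $d(m,gm)\le\|\cK\|+D$. By hyperbolicity the path comes within $O(\log t)$ of $m$. Starting there, we code a full period by a word with
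$$r_n=\ell+O(1),\qquad|\psi_n|\le\|\cK\|+O(\log t).$$
By expansivity, each word arises from boundedly many closed orbits. By the Harnack inequality, the sum of $e^{-\delta r_n}$ over all words with $|\psi_n|=O(\sqrt t)$ is $e^{O(\sqrt t)}$. So at most $e^{\delta t/2+O(\sqrt t)}$ closed orbits of length at most $t/2$ have a class of length $O(\sqrt t)$.

This bounds the short orbits. It also bounds the non-prime ones, since by Lemma \ref{lem:conj}(2) a root of $\cK$ has a class of length at most $\|\cK\|+O(1)$.

Orbits in $V_0$ are coded by words avoiding $\underline w$. Fix an eigenfunction $h=h_\xi$. For a suitable $n_0$, every point has a preimage of order $n_0$ whose first $n_0$ symbols contain $\underline w$. By the Harnack inequality, the part $\widehat L$ of $L_0^{n_0}$ that avoids $\underline w$ satisfies $\widehat Lh\le(1-c)h$. So the words that avoid $\underline w$, with $r_n\ge t/2-O(1)$ and $|\psi_n|=O(\sqrt t)$, have total weight at most $e^{-ct+O(\sqrt t)}$. The bound follows.
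\end{proof}

\subsection{Counting}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:anosov}]
Let $\Psi\in C(V)$. Integrating $\Psi$ along the flow from one section to the next gives a continuous function $\overline\Psi$ on the two-sided shift. Its sum over a periodic orbit is the integral of $\Psi$ along the closed orbit.

The sums in Corollary \ref{cor:periodic} are shift-invariant. So $\mathsf m$ is invariant, and the corollary extends to continuous functions on the two-sided shift, with $\mathsf m$ replaced by its natural extension. By Theorem \ref{thm:class} we have $p(t,\cK)\ge e^{-O(\sqrt t)}$, so the orbits of Lemma \ref{lem:negl} can be ignored. We obtain, uniformly over $\|\cK\|\le\lambda\sqrt t$,
$$\frac1{p(t,\cK)}\sum_{\mathfrak c}e^{-\delta\ell(\mathfrak c)}\,u(\ell(\mathfrak c)-t)\int_{\mathfrak c}\Psi\longrightarrow\mathsf m(\overline\Psi)\int u .$$
Here $\mathfrak c$ runs over the prime closed orbits of class $\cK$, and $\ell(\mathfrak c)$ is the length.

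Let $u$ approximate $e^{\delta x}1_{[-R,0]}(x)$, and note that $\ell(\mathfrak c)\sim t$ in this window. We have $p(t',\cK)\le Cp(t,\cK)$ for $t/2\le t'\le t$. So the orbits with $\ell(\mathfrak c)\le t-R$ form a proportion $O(e^{-\delta R})$ of the total. Letting $R\to\infty$,
$$\sum_{\ell(\mathfrak c)\le t}\frac1{\ell(\mathfrak c)}\int_{\mathfrak c}\Psi=\big(\mathsf m(\overline\Psi)+o(1)\big)\,\frac{e^{\delta t}\,p(t,\cK)}{\delta\,t}.$$
For $\Psi=1$ we have $\mathsf m(\overline\Psi)=\mathsf m(r)$. This proves (1) and (2), with
$$C_*=\frac{c_*\,\mathsf m(r)}{\delta},\qquad C_\cK=\frac{c_0\,\beta_\cK\,\mathsf m(r)}{\sqrt\pi\,\delta}.$$
General $\Psi$ gives (3), with the limit measure $\Psi\mapsto\mathsf m(\overline\Psi)/\mathsf m(r)$.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[\bf Proof of Lemma \ref{lem:basic}]
(1) By transitivity and invariance, any two states in the same or in neighbouring fibres are joined by a path of bounded length. Let $h\in\cC$ satisfy $L_sh\le h$. Keeping only this path in $L_s^nh\le h$ shows that the values of $h$ on the two states are comparable. The same holds for the masses of the states under a measure with $L_s^*\mu\le\mu$. Apply this to $h=G_sf$ and $\mu=G_s(\cdot,z)$, and note that $f\ge e^{-C_0}\|f\|_\infty$ on some state. Finally, $1\le G_s(a,a)\le G_0(e,e)$.

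(2) On $X_m$ we have $G_s1_a=G_sF_s^{\{m\}}1_a$. So $\|F_s^{\{m\}}1_a\|_\infty\asymp G_s(a,m)$ by (1). Now use $G_s1_a\ge G_sF_s^{\{m\}}1_a$ at $z_b$.

(3) We follow \cite{Gou}. For $s>0$, (1) and (A2) give
$$\eta(s)\le C\sum_n(n+1)L_s^n1_e(z_e)<\infty .$$
For all $g,g'$ there is $w$ of bounded length with $|gwg'|\ge|g|+|g'|$, and $(g,g')\mapsto gwg'$ is boundedly many-to-one on a product of two spheres \cite{Gou}. By (1) and (2), the sums $S_n=\sum_{|g|=n}H_s(g)$ satisfy $S_n^2\le C\sum_{0\le i\le C}S_{2n+i}$. Taking $n$ with $S_n$ maximal gives $\max S_n\le C$. Let $s\downarrow0$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:taub}]
The function $q^{-1/2}e^{-2\rho\sqrt q}$ is the Laplace transform of $(\pi x)^{-1/2}e^{-\rho^2/x}$. By Vitali's theorem, the convergence in (1) holds locally uniformly on $\Re q>0$. Hence $-t_j^{-3/2}\Lambda_j'(q/t_j)$ converges to the Laplace transform of $\pi^{-1/2}x^{1/2}e^{-\rho^2/x}$.

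Let $u$ be continuous and integrable, with compactly supported Fourier transform $\hat u(\theta)=\int u(x)e^{-i\theta x}dx$. Writing $t=t_j$,
$$t^{-1/2}\!\int u(x-t)\,xe^{-x/t}\,d\mathcal R_j(x)=-\frac1{2\pi}\int\hat u(\theta/t)\,e^{-i\theta}\,t^{-3/2}\Lambda_j'\Big(\frac{1-i\theta}t\Big)\,d\theta .$$
By (2) the integrand is dominated by $C|1-i\theta|^{-3/2}$. By dominated convergence and Fourier inversion, the limit is $\hat u(0)\,e^{-1}\pi^{-1/2}e^{-\rho^2}$. For positive measures, convergence on such test functions implies convergence on $C_c(\mathbb R)$ \cite[Ch.~10]{Bre}. On the support of a compactly supported $u(\cdot-t)$ we have $xe^{-x/t}\sim te^{-1}$, and the lemma follows. In the lattice case use Fourier inversion on $\mathbb Z$, so that $|\theta|\le\pi t$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem:conj}]
Let $l=\lim|g^n|/n\le\|\cK\|$. In a hyperbolic group $|g^2|\le|g|+l+O(1)$ \cite{CDP}, so $(g^{-1}|g)\ge(|g|-l)/2-O(1)$. Let $m$ be the point of $[e,g]$ at distance $j=\lfloor(|g|-l)/2\rfloor$ from $e$. It is within $O(1)$ of the point of $g^{-1}[e,g]$ at distance $j$ from $e$. So $gm$ is within $O(1)$ of the point of $[e,g]$ at distance $j$ from $g$. Hence $|m^{-1}gm|=l+O(1)$ and $|g|=2|m|+l+O(1)$. This proves (1) and (2), since $D$ is large.

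If $k$ is short then $|k^2|\ge2l\ge2|k|-O(1)$, so $(k^{-1}|k)=O(1)$. Part (3) follows from the local-to-global principle for quasi-geodesics.
\end{proof}

\end{document}
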